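# Polynomial fluctuations of directed polymers in every dimension, and nonexistence of variational minimizers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rassoul-Agha, Seppäläinen and Yilmaz conjectured that under very strong disorder the partition function, normalized by the quenched free energy, oscillates between $0$ and $\infty$. This implies that their variational formulas have no minimizers. We prove the conjecture for directed polymers in every dimension, for weights with all exponential moments, and show that the logarithm oscillates on a polynomial scale. The main step is a power-law lower bound on the fluctuations of the free energy, with an exponent depending only on the dimension.

## 1. Results

### The model

Let $d\ge2$, and let $\mathcal R$ be a finite set generating the group $\mathbb Z^d$. Assume that a linear functional $\mathsf t$, called time, equals $1$ on $\mathcal R$. Let $p$ be a probability with support $\mathcal R$. This covers the walk $\mathcal R=\{e_1,\dots,e_d\}$ of [RSY], and also the space-time graph of any nondeterministic finite-range walk. Thus $d$ is the space-time dimension.

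Let $(\omega_x)_{x\in\mathbb Z^d}$ be i.i.d. under $\mathbb P$, with a nondegenerate law $\nu$ such that
$$\mathbb E e^{a\omega_0}<\infty\qquad\text{for all }a\in\mathbb R .$$
The inverse temperature is absorbed in $\omega$. A path $(\pi_0,\dots,\pi_n)$ has weight $\prod_{t<n}p(\pi_{t+1}-\pi_t)e^{\omega_{\pi_t}}$. Let $Z(x,y)$ be the total weight of the paths from $x$ to $y$, and put $Z_n=\sum_{\mathsf t(y)=n}Z(0,y)$. The polymer measure $\mu=\mu_\omega$ on $N$-step paths from $0$ is proportional to the weight. It is standard [Co] that almost surely
$$\Lambda_q:=\lim_n\tfrac1n\log Z_n=\lim_n\tfrac1n\mathbb E\log Z_n=\sup_n\tfrac1n\mathbb E\log Z_n\le\Lambda_a:=\log\mathbb Ee^{\omega_0}.$$
Disorder is *weak* if $Z_ne^{-n\Lambda_a}$ has a positive limit, *strong* otherwise, and *very strong* if $\Lambda_q<\Lambda_a$. Put $h_n=Z_ne^{-n\Lambda_q}$.

### Previous results

**Minimizers.** For $\mathcal R=\{e_1,\dots,e_d\}$ and a local potential $V$, it is proved in [RSY] that
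$$\Lambda_q=\inf_g\ \operatorname*{ess\,sup}_\omega\ \log\sum_{z\in\mathcal R}\frac{e^{V(\omega,z)}g(T_z\omega)}{d\,g(\omega)},$$
where $T_z$ is the shift. The infimum runs over functions of $(\omega_x)_{x\in\mathbb Z_+^d}$ that are positive, in formula (qVar1), or bounded away from zero, in formula (qVar2). Theorems 2.8 and 2.10 of [RSY] say:

* **(F1)** Under weak disorder, (qVar1) has a minimizer, unique up to a scalar. Formula (qVar2) has none unless $Z_1$ is deterministic.
* **(F2)** Under strong disorder, *if* $\limsup h_n>0$ almost surely, then neither formula has a minimizer.

The hypothesis of (F2) was verified there only for the planar log-gamma polymer, using [BCR]. Conjecture 2.13 of [RSY] asserts that $\liminf h_n=0$ and $\limsup h_n=\infty$ under very strong disorder.

**Disorder regimes.** Junk and Lacoin [JL1, JL2] have since proved the following for the weights $\beta\omega$.

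* **(F3)** There is $\beta_c$ such that disorder is weak for $\beta<\beta_c$ and very strong for $\beta>\beta_c$. If the difference of two independent walks is recurrent, which is the case $d\le3$, then $\beta_c=0$. If it is transient and the first meeting time $T$ satisfies $P(n\le T<\infty)=O(n^{-\alpha})$ with $\alpha>1/2$, then disorder is weak at $\beta_c$. The last condition holds for $d\ge5$.

**Fluctuations.** For general weights and $d=2$, the best lower bound I know on the fluctuations of $\log Z_n$ is of order $\sqrt{\log n}$ [P, BC1]. In the plane, power laws are known for solvable models [S, BCR], for continuum models [CY], and under curvature hypotheses [P]. For the lattice model at fixed temperature I know of no power-law lower bound when $d\ge3$, and of no proof that the fluctuations diverge when $d\ge4$.

**Path localization.** This is known at sufficiently low temperature for certain bounded weights [Ch]. It is also known for Gaussian weights when the quenched and annealed free energies have different derivatives [BC2, B].

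### New results

In Theorems 1–3, assume very strong disorder.

**Theorem 1.** *There is $\chi>0$, depending only on $d$, such that almost surely*
$$\limsup_{n\to\infty}\frac{\log Z_n-n\Lambda_q}{n^{\chi}}=+\infty,\qquad \liminf_{n\to\infty}\frac{\log Z_n-n\Lambda_q}{n^{\chi}}=-\infty .$$

**Theorem 2.** *There are $\chi_0,\varepsilon_0\in(0,1)$, depending only on $d$, such that for all large $N$*
$$\sup_{a\in\mathbb R}\mathbb P\big(|\log Z_N-a|\le N^{\chi_0}\big)\le1-\varepsilon_0 .$$
*In particular, $\operatorname{Var}\log Z_N\ge\varepsilon_0N^{2\chi_0}$.*

Let $Q(d\omega,\pi)=\mathbb P(d\omega)\mu_\omega(\pi)$. Write $\mu(\pi_t)$ for the $\mu_\omega$-probability of visiting the site $\pi_t$.

**Theorem 3.** $\displaystyle\lim_{\delta\downarrow0}\limsup_{N\to\infty}\frac1N\sum_{t<N}Q\big(\mu(\pi_t)\le\delta\big)=0.$

**Corollary 4.** *In the setting of [RSY], let $V(\omega,z)=\beta\omega_0+\lambda\cdot z$, with $\beta>0$ and $\lambda\in\mathbb R^d$.*

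1. *Under very strong disorder, neither (qVar1) nor (qVar2) has a minimizer.*
2. *Except possibly when $d=4$ and $\beta=\beta_c$, formula (qVar1) has a minimizer if and only if disorder is weak, and (qVar2) never has one.*

The exponents obtained are very small. The conjecture in [RSY] also allows weaker moment assumptions and potentials whose dependence on the step is random. I do not treat those cases.

We prove Theorems 3, 2 and 1 in that order. Very strong disorder is assumed until the proof of Corollary 4.

## 2. Preliminaries

Constants $c,C$ may depend on $\nu$ and $p$. Fix $u_0<u_1$ with $\nu(-\infty,u_0]>0$ and $\nu[u_1,\infty)>0$. We use the following elementary facts.

* A log partition function is convex in the weights. Its derivative in $\omega_x$ is the probability of visiting $x$.
* For large $N$, at most $N^d$ sites are reachable at any one time up to $N$. The maximum of $|\omega_x|$ over all sites reachable in at most $N$ steps has mean $O(\log N)$.
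* Relative entropy satisfies $\mathbb E'f\le D(\mathbb P'\|\mathbb P)+\log\mathbb Ee^f$. In particular, if $D(\mathbb P'\|\mathbb P)\le C$ and $\mathbb P'(A)\ge c$, then $\mathbb P(A)$ has a positive lower bound depending only on $c$ and $C$.
* If $\log G$ is $b$-Lipschitz on $\mathbb R$, then
$$c_be^{-b|u|}\le \frac{G(u)}{\int G\,d\nu}\le C_be^{b|u|}.\tag{1}$$

The next estimate is standard; compare [LW].

**Lemma 5.** *Let $F$ be the logarithm of the total weight of a nonempty set of $n$-step paths from $0$. Then $\mathbb Ee^{\theta(F-\mathbb EF)}\le e^{C\theta^2n}$ for $|\theta|\le1$.*

*Proof.* Reveal the time layers in order, and let $D_t$ be the martingale differences of $F$. Setting layer $t$ to zero subtracts from $F$ a quantity $Y=\log\sum_x\alpha_xe^{\omega_x}$, where the probability vector $\alpha$ does not depend on that layer. By Jensen's inequality, $\mathbb E[e^{\pm Y}\mid\text{other layers}]\le\mathbb Ee^{\pm\omega_0}$. Since $D_t$ is also the $t$-th martingale difference of $Y$, we get $\mathbb E[e^{|D_t|}\mid\text{earlier layers}]\le C$. Now use $e^{\theta u}\le1+\theta u+\theta^2e^{|u|}$. ∎

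## 3. Path localization

The *type* $\tau\in\mathbb Z_+^{\mathcal R}$ of a path counts its steps of each kind. Let $Z_x[\tau]$ be the total weight of the paths of type $\tau$ from $x$. For a type of length $k$, put
$$f(\tau)=\mathbb E\log Z_0[\tau]\le k\Lambda_q,\qquad \operatorname{gap}(\tau)=\log\mathbb EZ_0[\tau]-f(\tau)\ge0 .$$

**Lemma 6.** *There is $\varepsilon>0$ such that, for large $k$, every type of length $k$ with $f(\tau)\ge k(\Lambda_q-\varepsilon)$ has $\operatorname{gap}(\tau)\ge\varepsilon k$.*

*Proof.* Let $m_x$ be the probability that the polymer of type $\tau$ visits $x$. Put $\operatorname{ov}(\tau)=k^{-1}\sum_{\mathsf t(x)<k}\mathbb Em_x^2\le1$.

*Step 1: a small gap forces a small overlap.* Let $Q^\tau$ be the joint law of the environment and this polymer. Let $\hat Q$ have density $Z_0[\tau]/\mathbb EZ_0[\tau]$ with respect to $Q^\tau$. Then $D(Q^\tau\|\hat Q)=\operatorname{gap}(\tau)$. Under $\hat Q$ the weights on the path are i.i.d. with law $\hat\nu(du)=e^{u-\Lambda_a}\nu(du)$.

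Put $\varphi(u)=1_{u\le u_0}-\hat\nu(-\infty,u_0]$. The entropy inequality and Hoeffding's lemma give
$$\sum_{\mathsf t(x)<k}\mathbb E[m_x\varphi(\omega_x)]\le\sqrt{k\operatorname{gap}(\tau)} .$$
Given the other weights, $m_x=ae^{\omega_x}/(1-a+ae^{\omega_x})\le ae^{|\omega_x|}$ for some $a\in[0,1]$. Hence
$$\int m_x\varphi\,d\nu=e^{\Lambda_a}\operatorname{Cov}_{\hat\nu}\Big(1_{u\le u_0},\frac a{1-a+ae^u}\Big)\ge ca^2\ge c'\!\int m_x^2\,d\nu .$$
Here we used that both functions in the covariance are nonincreasing, and that the second drops by at least $ca^2$ between $u_0$ and $u_1$. Therefore
$$\operatorname{ov}(\tau)\le C\sqrt{\operatorname{gap}(\tau)/k}.\tag{2}$$

*Step 2: inserting a step, as in the cavity method.* Let $\tau^+$ be $\tau$ with one more step $z$. Then $Z_0[\tau^+]=(\tau_z+1)^{-1}\sum_{t=0}^kZ^{(t)}$, where $Z^{(t)}$ is the weight of the paths of type $\tau^+$ whose step from time $t$ is $z$. Deleting that step and its layer shows that $Z^{(t)}$ has the law of
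$$p(z)e^{\Lambda_a}Z_0[\tau]X_t,\qquad X_t=\sum_{\mathsf t(x)=t}m_xe^{\tilde\omega_x-\Lambda_a},$$
where $\tilde\omega$ is an independent copy of $\omega$. Conditionally on $\omega$, the variable $X_t$ has mean one, so
$$-E\log X_t\le E\frac{(X_t-1)^2}{X_t}\le\|X_t-1\|_4^2\,\|X_t^{-1}\|_2\le C\sum_{\mathsf t(x)=t}m_x^2 .$$
Using Jensen's inequality for the average over $t$, we obtain
$$\frac{\mathbb EZ_0[\tau^+]}{\mathbb EZ_0[\tau]}=\frac{(k+1)p(z)}{\tau_z+1}e^{\Lambda_a},\qquad \operatorname{gap}(\tau^+)\le\operatorname{gap}(\tau)+C\big(\operatorname{ov}(\tau)+k^{-1}\big).\tag{3}$$

*Step 3.* Suppose $f(\tau)\ge k(\Lambda_q-\varepsilon)$ and $\operatorname{gap}(\tau)<\varepsilon k$, with $k$ large in terms of $\varepsilon$. Choose $z$ with $\tau_z\le kp(z)$, and insert it $r=\lceil\sqrt\varepsilon k\rceil$ times.

By (3), all intermediate gaps are at most $C\sqrt\varepsilon k$. By (2), all intermediate overlaps are at most $C\varepsilon^{1/4}$. By (3) again, each insertion increases $f$ by at least $\Lambda_a-C\varepsilon^{1/4}$. Thus
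$$(k+r)\Lambda_q\ge k(\Lambda_q-\varepsilon)+r(\Lambda_a-C\varepsilon^{1/4}).$$
For small $\varepsilon$ this contradicts $\Lambda_q<\Lambda_a$. ∎

**Proof of Theorem 3.** Fix a large $k$. For $t\le N-k$, let $\tau_t$ be the type of $\pi_{[t,t+k]}$, and put $Y_t=\log Z_{\pi_t}[\tau_t]$.

Cut the path at the times congruent to $r$ modulo $k$, and call the list of types of the pieces its *skeleton*. There are at most $e^{C(N/k)\log k}$ skeletons. For a fixed skeleton, the partition functions of the pieces are independent. Lemma 5 with $\theta=\pm k^{-1/2}$ and a union bound give
$$E_Q\sum_{t\equiv r}|Y_t-f(\tau_t)|\le C(N/k)\sqrt k\log k .$$
The product of the partition functions of the pieces is $Z_N\,\mu(\text{skeleton})$. The two incomplete end pieces contribute at most $Ck\log N$ to its mean logarithm. Hence
$$E_Q\sum_{t\equiv r}Y_t\ge N\Lambda_q-o(N)-C(N/k)\log k .$$
Sum both bounds over $r$. The nonnegative variables $|Y_t-f(\tau_t)|$ and $k\Lambda_q-f(\tau_t)$ then have time-averaged means at most $C\sqrt k\log k+o(1)$. Put $X_{x,\tau}=Z_x[\tau]/\mathbb EZ_x[\tau]$ and $\eta_k=e^{-\varepsilon k/2}$. Lemma 6 and Markov's inequality give
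$$\limsup_N\frac1N\sum_{t\le N-k}Q(X_{\pi_t,\tau_t}>\eta_k)\le Ck^{-1/2}\log k.\tag{4}$$

Now fix $t$ and condition on the weights outside the times $[t,t+k)$. Then
$$\mu(\pi_t=x,\tau_t=\tau)=a_{x,\tau}X_{x,\tau}/S,\qquad S=\sum_{x,\tau}a_{x,\tau}X_{x,\tau},$$
for a fixed probability vector $a$. Let $b\in(0,1)$, and call $x$ *light* if $\sum_\tau a_{x,\tau}\le b^2$. Let $A$ be the $a$-mass of the light sites.

The light part of $S$ has mean $A$. By finite range of dependence, its variance is at most $C_kb^2A$. Let $S'$ be the sum of the light terms with $X_{x,\tau}\le\eta_k$, so that $S'\le\eta_kA$.

If $A\ge b$, Chebyshev's inequality gives $E[S'/S]\le2\eta_k+C_kb$. If $A<b$, Jensen's inequality gives $E[S'/S]\le bE[S^{-1}]\le C_kb$. At most $b^{-2}$ sites are not light. Therefore
$$Q\big(X_{\pi_t,\tau_t}\le\eta_k,\ \mu(\pi_t)\le\delta\big)\le2\eta_k+C_kb+\delta b^{-2}.$$
Combine this with (4), and let $\delta\to0$, $b\to0$ and $k\to\infty$ in that order. ∎

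## 4. Polynomial fluctuations

We will raise $N^c$ weights along the polymer while keeping the density of the modified law bounded. The modification is built scale by scale, and carries a label $\ell$ that controls the logarithm of this density. Hiding a modification in one of many time slots lowers its label. When the label is low, we can afford to combine two modifications.

Hiding works at most scales because the position of the polymer has entropy $O(\log N)$. This is the step that fails on a tree. Playing favourable stretches of the path against polynomial volume growth is inspired by [JL1]. Deducing fluctuations from a perturbation of the environment is in the spirit of [BC1].

### 4.1. Swaps

Fix a large $N$, and add to $Q$ an independent copy $\tilde\omega$ of the environment. A *configuration* is a triple $\zeta=(\omega,\tilde\omega,\pi)$. Thus $Q$ has density $\mu_\omega(\pi)$ with respect to the *reference measure* $\mathbb P\otimes\mathbb P\otimes\text{counting}$.

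Let $\omega_{<t}$ denote the weights at times before $t$, and put $\zeta_{\le t}=(\omega_{<t},\tilde\omega_{<t},\pi_{[0,t]})$. An expression such as $\mu(\pi_S\mid\pi_s,\pi_t)$ is the probability of agreeing with $\pi$ at the times in $S$, given agreement at times $s$ and $t$.

For a set $T$ of times, $\zeta^T=(\omega^T,\tilde\omega^T,\pi)$ is obtained by exchanging $\omega_{\pi_a}$ and $\tilde\omega_{\pi_a}$ for all $a\in T$. This involution preserves the reference measure. Put $\Delta_a=\tilde\omega_{\pi_a}-\omega_{\pi_a}$, and call $T$ *admissible* if $\Delta_a>0$ for all $a\in T$.

For an integer interval $I=[s,t]\subset[0,N]$ and $T\subset[s,t)$, define
$$\rho_I(\zeta,T)=\frac{\mu_\omega(\pi_I\mid\pi_s,\pi_t)}{\mu_{\omega^T}(\pi_I\mid\pi_s,\pi_t)},\qquad \rho_*(\zeta,T)=\frac{\mu_\omega(\pi)}{\mu_{\omega^T}(\pi)} .$$
We treat $*$ as the interval $[0,N]$ with a free endpoint, and we often omit $\zeta$. For admissible $T$ we have $\rho_I(T)\le1$.

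**Lemma 7.** *Let $I'=[u,v]\subset I$, where $I$ may be $*$, and let $\zeta\sim Q$. Let $T\subset I\cap[0,u)$ be a random admissible set whose conditional law given $\zeta$ depends only on $\zeta_{\le u}$. Then*
$$E\log^+\max_{T'}\frac{\rho_I(T\cup T')}{\rho_I(T)\,\rho_{I'}(T')}\le2,$$
*where the maximum is over admissible $T'\subset[u,v)$.*

*Proof.* Condition on $\omega$, $\tilde\omega$, $\pi_{[0,u]}$ and $T$, and also on $\pi_t$ if $I=[s,t]$. Let $m$ and $m^T$ be $\mu_\omega$ and $\mu_{\omega^T}$, conditioned on $\pi_s,\pi_t$ unless $I=*$. These are Markov chains with the same transitions from time $u$ on. The rest of $\pi$ has law $m(\cdot\mid\pi_u)$.

Put $\delta_S=\prod_{a\in S}(e^{\Delta_a}-1)\ge0$. Expanding the effect of the raised weights shows that the ratio in the lemma equals
$$\frac{\sum_{S\subset T'}\delta_S\,m^T(\pi_S)}{\sum_{S\subset T'}\delta_S\,m(\pi_S\mid\pi_u,\pi_v)} .$$
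If $S$ has minimum $a$ and maximum $b$, the Markov property gives
$$\frac{m^T(\pi_S)}{m(\pi_S\mid\pi_u,\pi_v)}=U_aV_b,\qquad U_a=\frac{m^T(\pi_a)}{m(\pi_a\mid\pi_u)},\qquad V_b=\frac{m(\pi_v\mid\pi_u)}{m(\pi_v\mid\pi_b)} .$$

The variable $U_a$ is the likelihood ratio of $m^T$ against the true law, for the path from time $a$ on. So it is a nonnegative supermartingale as $a$ decreases, with mean at most one. Given $\pi_v$, the variable $V_b$ is the likelihood ratio of $m(\cdot\mid\pi_u)$ against the true law, for $\pi_{[u,b]}$. So it has the same properties as $b$ increases.

The maximal inequality gives $E\log^+\max_aU_a\le1$ and $E\log^+\max_bV_b\le1$. For every $T'$, the ratio is at most $\max(1,\max_aU_a\max_bV_b)$. ∎

### 4.2. Most scales are good

Let $L\ge80$ be an integer, to be chosen in terms of $d$ only. Put $K=L^3$ and $\kappa=1/K$. An integer $n_0$, independent of $N$, will be chosen after $L$. Put $n_j=n_0(3K)^j$, and let $J$ be maximal with $n_J\le N/2$. Then $J\sim\log N/\log(3K)$.

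A *window of level $j$* is an integer interval $I=[s,t]\subset[0,N]$ of length $n_j$. If $j\ge1$, its middle third $[u,v]$ splits into $K$ consecutive windows of level $j-1$, called its *slots*. For $j\ge1$ define
$$q_I=Q(\pi_{[0,v]}\mid\omega_{<t}),\qquad \Xi_I=\frac{q_I}{Q(\pi_{[0,s]}\mid\omega_{<u})\ \mu(\pi_{[s,v]}\mid\pi_s,\pi_t)},\qquad \mathcal G_I=\{|\log\Xi_I|\le L/3\}.$$
Here $Q(\cdot\mid\omega_{<t})$ is the average of $\mu_\omega$ over the later weights, so these quantities are defined everywhere. They depend only on $\zeta_{\le t}$. At level $0$ put $\mathcal G_I=\emptyset$.

Swaps in $[u,v)$ change neither $Q(\pi_{[0,s]}\mid\omega_{<u})$ nor $\mu(\pi_{[v,t]}\mid\pi_v,\pi_t)$. Consequently
$$\rho_I(\zeta^T,T)=\frac{q_I(\zeta^T)\,\Xi_I(\zeta)}{q_I(\zeta)\,\Xi_I(\zeta^T)}\qquad\text{for }T\subset[u,v).\tag{5}$$

Independently of $\zeta\sim Q$, let $I^J$ be a uniform window of level $J$, and let $I^j$ be a uniform slot of $I^{j+1}$. Each $I^j$ takes any given value with probability at most $2/N$. We write $\mathsf P,\mathsf E$ for the joint law of all random objects in this section. Put $e_j=\mathsf P(\zeta\notin\mathcal G_{I^j})$.

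**Lemma 8.** *For large $N$, $\ \sum_{j=1}^Je_j\le27dJ\log(3K)/L$.*

*Proof.* Given $\omega_{<t}$, the path $\pi_{[0,t]}$ is a Markov chain with the same bridges as $\mu$. Bayes' formula therefore gives $\log\Xi_I=\iota_1-\iota_2$, where
$$\iota_1=\log\frac{Q(\pi_s\mid\omega_{<t})}{Q(\pi_s\mid\omega_{<u})},\qquad \iota_2=\log\frac{Q(\pi_t\mid\pi_v,\omega_{<t})}{Q(\pi_t\mid\pi_s,\omega_{<t})}.$$
Both satisfy $E_Qe^{-\iota}\le1$, and hence $E_Q|\iota|\le E_Q\iota+2$. In terms of conditional Shannon entropy,
$$E_Q\iota_1=H(\pi_s\mid\omega_{<s+n_j/3})-H(\pi_s\mid\omega_{<s+n_j}),$$
$$E_Q\iota_2=H(\pi_t\mid\pi_{t-n_j},\omega_{<t})-H(\pi_t\mid\pi_{t-n_j/3},\omega_{<t}).$$
These are increments of monotone functions with values in $[0,d\log N]$, over the disjoint intervals $[n_j/3,n_j]$. For fixed $s$, the first therefore sums over $j$ to at most $d\log N$. For fixed $t$, so does the second. Thus
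$$\sum_{j=1}^J\mathsf E|\log\Xi_{I^j}|\le4d\log N+4J\le9dJ\log(3K).$$
Now apply Markov's inequality. ∎

### 4.3. The construction

For every window $I=[s,t]$ and every $\zeta$, we define a finitely supported law $\mathbf P^I_\zeta$ of a pair $(\mathcal T,\ell)$. Here $\mathcal T\subset[s,t)$ is admissible and $\ell\ge L$. Write
$$w_I(\zeta,T)=\rho_I(\zeta,T)\,\mathbf E_\zeta^I[e^{-\ell};\mathcal T=T],\qquad g_I(\zeta)=\sum_Tw_I(\zeta^T,T)\,1_{\mathcal G_I}(\zeta^T).$$
The construction will have two properties.

* **(P1)** The law $\mathbf P_\zeta^I$ depends only on $\zeta_{\le t}$. At positive levels, $\mathcal T\subset[u,v)$, and the law of $\mathcal T$ depends only on $\zeta_{\le v}$.
* **(P2)** For every $\zeta$, $\ \sum_Tw_I(\zeta^T,T)\le1$.

In particular, $g_I$ takes values in $[0,1]$ and depends only on $\zeta_{\le t}$.

**Level 0.** Take $\mathcal T=\{a\in[s,t):\Delta_a>0\}$ and $\ell=L+n_0$. Property (P1) is clear. Property (P2) holds because $\rho_I\le1$ and there are only $2^{n_0}$ sets $T$.

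**Inductive step.** Let $I_1,\dots,I_K$ be the slots of $I$ in time order. Put
$$\sigma_i=\frac1K\Big(1+\sum_{k<i}g_{I_k}\Big)\le1,\qquad \phi_i=\begin{cases}\sigma_i^{-1/2}&\text{on }\mathcal G_{I_i},\\1&\text{otherwise.}\end{cases}$$
Given $\zeta$, make two independent draws $(i,T,l)$ and $(i',T',l')$. Each draw consists of a uniform slot index and a sample from the law for that slot.

* If $i\ne i'$ and $l=l'=L$, we *merge*:
$$\mathcal T=T\cup T',\qquad\Theta=\frac{\rho_I(T\cup T')}{\rho_{I_i}(T)\rho_{I_{i'}}(T')},\qquad\ell=2L+\log4+\log^+\Theta .$$
* Otherwise we keep the first draw:
$$\mathcal T=T,\qquad\Theta=\frac{\rho_I(T)}{\rho_{I_i}(T)},\qquad\ell=\max\{L,\ l-\log\phi_i+\log4+\log^+\Theta\}.$$

Property (P1) follows by induction, since the decision to merge involves only the two draws.

We check (P2). Without a merge, $\rho_Ie^{-\ell}\le\frac14\phi_i\rho_{I_i}e^{-l}$. Swaps in $I_i$ do not change $\sigma_i$. So this case contributes at most
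$$\frac1{4K}\sum_i\sum_T\phi_i(\zeta^T)w_{I_i}(\zeta^T,T)\le\frac1{4K}\sum_i\big(1+g_{I_i}\sigma_i^{-1/2}\big)\le\frac14\Big(1+\int_0^1x^{-1/2}dx\Big)=\frac34 .$$
The last inequality uses $\sigma_i\ge K^{-1}\sum_{k\le i}g_{I_k}$.

Merges contribute at most
$$\frac2{4K^2}\sum_{i<i'}\sum_{T,T'}w_{I_i}(\zeta^{T\cup T'},T)\,w_{I_{i'}}(\zeta^{T\cup T'},T').$$
By (P1), the first factor equals $w_{I_i}(\zeta^T,T)$. Sum over $T'$ using (P2) at $\zeta^T$, and then over $T$ using (P2) at $\zeta$. The result is at most $1/4$, which proves (P2).

Lemma 7 gives
$$\mathsf E\log^+\Theta\le6.\tag{6}$$
Indeed, the case without a merge contributes at most $2$, by the lemma with an empty first set. For a merge with $i<i'$, write $\Theta$ as the product of $\rho_I(T)/\rho_{I_i}(T)$ and $\rho_I(T\cup T')/(\rho_I(T)\rho_{I_{i'}}(T'))$. Drop the condition $l=l'=L$ and apply the lemma to each factor. The case $i'<i$ is symmetric.

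**Lemma 9.** *For a window of positive level, $E_Qg_I\le e^{-L/3}+Q(\mathcal G_I^c)$.*

*Proof.* For $\zeta\in\mathcal G_I$, identity (5) and the bound $\ell\ge L$ give
$$g_I(\zeta)\le e^{-L/3}\sum_T\mathbf P^I_{\zeta^T}(\mathcal T=T)\,\frac{q_I(\zeta^T)}{q_I(\zeta)}.$$
By (P1), the sum depends only on $(\omega_{<t},\tilde\omega_{<t},\pi_{[0,v]})$. Under $Q$, this triple has density $q_I$ with respect to $\mathbb P\otimes\mathbb P\otimes\text{counting}$. The change of variables $\zeta\mapsto\zeta^T$ in each term shows that the sum has $Q$-mean one. Off $\mathcal G_I$, use $g_I\le1$. ∎

### 4.4. Merges occur at a positive fraction of scales

Run the construction on $I^J$, and follow the first draw at every level. This realizes the windows $I^j$ of §4.2, together with outputs $(\mathcal T_j,\ell_j)$. Given $\zeta$ and $I^j$, the output has law $\mathbf P_\zeta^{I^j}$.

For the step from level $j$ to level $j+1$, let $\mathcal M_j$ be the event of a merge. Let $\mathcal H_j$ be the event that the first draw has $\phi_i\ge e^{20}$. Put $p_j=\mathsf P(\ell_j=L)$ and $M_j=\sum_{k<j}1_{\mathcal M_k}$.

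Lemma 9 and Markov's inequality for $\sigma_i$ give, for $j\ge1$,
$$\mathsf P(\mathcal H_j^c)\le e_j+e^{40}\big(K^{-1}+e^{-L/3}+e_j\big).$$
By Lemma 8 we can now fix $L=L(d)$ so that $\sum_{j<J}\mathsf P(\mathcal H_j)\ge J/2$ for large $N$, whatever the fixed value of $n_0$.

The definition of the label implies
$$\ell_{j+1}-\ell_j\le\log4+\log^+\Theta-20\cdot1_{\mathcal H_j}+(L+20)1_{\mathcal M_j}+20\cdot1_{\{\ell_{j+1}=L\}}.$$
Take expectations and sum, using (6), $\mathsf P(\mathcal M_j)\le p_j$ and $\ell_J\ge L$. This gives
$$0\le n_0+8J-10J+(L+40)\sum_{j<J}p_j+20 .$$
Hence $\sum_{j<J}p_j\ge J/L$ for large $N$.

The two draws are conditionally i.i.d., so $\mathsf P(\mathcal M_j)\ge p_j^2-1/K$. It follows that $\mathsf EM_J\ge(L^{-2}-L^{-3})J\ge\kappa J$. Since $M_J\le J$,
$$\mathsf P(M_J\ge\kappa J/2)\ge\kappa/2.\tag{7}$$

### 4.5. Proof of Theorem 2

Put $\Gamma(T)=\sum_{a\in T}\mu(\pi_a)\Delta_a$ and $\Gamma_j=\Gamma(\mathcal T_j)\ge0$. By convexity,
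$$\log Z_N(\omega^{\mathcal T_j})\ge\log Z_N(\omega)+\Gamma_j.\tag{8}$$

*The gain at level 0.* Given $\pi$ and all other weights, $\omega_{\pi_a}$ has a density with respect to $\nu$ whose logarithm is $1$-Lipschitz. By (1), the event $\{\omega_{\pi_a}\le u_0,\ \tilde\omega_{\pi_a}\ge u_1\}$ has conditional probability at least $c$. Choose $n_0$ so that, with probability at least $1-\kappa/8$, this event occurs at one of the $n_0$ swap times of $I^0$. Theorem 3 then provides $c_0>0$ such that, for large $N$,
$$\mathsf P(\Gamma_0\ge c_0)\ge1-\kappa/4.\tag{9}$$

*Growth of the gain.* We claim that
$$\mathsf E\big[2^{M_j}\Gamma_0\mid\zeta,I^j,\mathcal T_j,\ell_j\big]=\Gamma_j.\tag{10}$$
This is trivial for $j=0$. For the inductive step, first condition on $\zeta$, $I^{j+1}$ and both draws. The conditional mean of $2^{M_{j+1}}\Gamma_0$ is $\Gamma(T)$ without a merge, and $2\Gamma(T)$ with one. The event of a merge and the merged output are symmetric in the two draws. So, when we condition only on the output, $2\Gamma(T)$ may be replaced by $\Gamma(T)+\Gamma(T')=\Gamma_{j+1}$. This proves (10).

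In particular, $\mathsf P(2^{M_j}\Gamma_0>r\Gamma_j)\le1/r$ for every $r>0$.

By (7) and (9), the event $\{M_J\ge\kappa J/2,\ \Gamma_0\ge c_0\}$ has probability at least $\kappa/4$. On this event, at least $\kappa J/5$ indices $j<J$ satisfy both $\mathcal M_j$ and $M_j\ge\kappa J/4$. Each such index has $\ell_j=L$. Hence for some deterministic $j$,
$$\mathsf P\big(\ell_j=L,\ M_j\ge\kappa J/4,\ \Gamma_0\ge c_0\big)\ge\kappa^2/20 .$$
Take $r=40/\kappa^2$ and $\chi_0=\kappa\log2/(5\log(3K))$. For large $N$ we get
$$\mathsf P(\ell_j=L,\ \Gamma_j>2N^{\chi_0})\ge\kappa^2/40 .$$
Put $\Theta_*=\rho_*(\mathcal T_j)/\rho_{I^j}(\mathcal T_j)$. By Lemma 7 and Markov's inequality, the event
$$\mathcal A=\{\ell_j=L,\ \Gamma_j>2N^{\chi_0},\ \log\Theta_*\le160/\kappa^2\}$$
has probability at least $\kappa^2/80$.

*Change of measure.* Let $\mathcal E$ be an event for the environment. Condition on $I^j=I$ and integrate against the reference measure. Changing variables and using (P2),
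$$\begin{aligned}\mathsf E\big[e^{-\ell_j}\Theta_*^{-1}1_{\mathcal E}(\omega^{\mathcal T_j})\mid I^j=I\big]&=\sum_T\int\mu_{\omega^T}(\pi)\,w_I(\zeta,T)\,1_{\mathcal E}(\omega^T)\\&=\int\mu_\omega(\pi)1_{\mathcal E}(\omega)\sum_Tw_I(\zeta^T,T)\le\mathbb P(\mathcal E).\end{aligned}$$
Take $\mathcal E=\{|\log Z_N-a|>N^{\chi_0}\}$. On $\mathcal A$, inequality (8) puts at least one of $\omega$ and $\omega^{\mathcal T_j}$ in $\mathcal E$. Therefore
$$\kappa^2/80\le\big(1+e^{L+160/\kappa^2}\big)\mathbb P(\mathcal E).$$
Since $L$ and $\kappa$ depend only on $d$, Theorem 2 follows. ∎

## 5. Lower deviations force upper deviations

Theorem 2 leaves open that all the fluctuations occur below $n\Lambda_q$. The next lemma is the first step in excluding this. For Gaussian weights it follows from Ehrhard's inequality; compare [PV]. We use a sequential coupling in the style of Marton.

**Lemma 10.** *For every $\delta>0$ there are $\delta'>0$ and $a_0$ with the following property. Let $F=\log Z(0,y)+b$, where $y$ is reachable and $b\in\mathbb R$, and let $a\ge a_0$. If $\mathbb P(F\ge0)\ge\delta$ and $\mathbb P(F\le-a)\ge\delta$, then $\mathbb P(F\ge2a)\ge\delta'$.*

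*Proof.* Constants may now depend on $\delta$. Enumerate the weights on which $F$ depends as $\omega_1,\omega_2,\dots$, and put $m_i=\partial_iF\in(0,1]$. Let $\psi=(1+e^{-F})^{-1}$, and let $\omega'$ have law $\mathbb P'=\psi\,\mathbb P/\mathbb E\psi$. Since $\mathbb E\psi\ge\delta/2$,
$$D(\mathbb P'\|\mathbb P)\le C,\qquad\mathbb P'(F\le-a/2)\le Ce^{-a/2}.\tag{11}$$

Let $r_i(u)$ be the conditional density of $\omega_i'$ with respect to $\nu$, given the earlier coordinates. Define
$$v_i=\int r_i'\,d\nu=\frac{\mathbb E[\psi(1-\psi)m_i\mid\omega_1,\dots,\omega_{i-1}]}{\mathbb E[\psi\mid\omega_1,\dots,\omega_{i-1}]}.$$
The logarithms of $\psi$, $1-\psi$ and $m_i$ are $1$-Lipschitz in every coordinate. Hence $\log v_i$ and $\log r_i'$ are $4$-Lipschitz in every coordinate. Applying (1) to $r_i'$ and using $\int r_i\,d\nu=1$, we get
$$|r_i(u)-1|\le Cv_ie^{4|u|},\qquad\int|r_i-1|\,d\nu\ge cv_i.\tag{12}$$
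The chain rule for entropy, Pinsker's inequality and (11) give
$$\mathbb E'\sum_iv_i^2\le C.\tag{13}$$
From now on $m_i$, $v_i$ and $r_i$ are evaluated at $\omega'$.

*Lowering weights.* Given $\omega'$, treat the coordinates independently. Keep coordinate $i$ with probability $\min(1,1/r_i(\omega_i'))$. Otherwise redraw it from the law proportional to $(1-r_i)_+\nu$. Revealing the coordinates in order shows that the result $\omega$ has law $\mathbb P$.

By (12), $E[|\omega_i'-\omega_i|\mid\omega']\le Cv_ie^{5|\omega_i'|}$. Convexity gives
$$E\big[(F(\omega')-F(\omega))_+\mid\omega'\big]\le CX,\qquad X:=\sum_im_iv_ie^{5|\omega_i'|}.$$
For large $a$, (11) shows that $F(\omega')-F(\omega)\ge a/2$ with probability at least $\delta/2$. The conditional Markov inequality then gives $\mathbb E'[X/(a+X)]\ge c$.

Put $Y=\sum_im_iv_i1_{\{\omega_i'\le u_0\}}\le X$. The logarithm of $\psi m_iv_i/(a+X)$ is $C$-Lipschitz in coordinate $i$. Applying (1) term by term gives
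$$\mathbb E'\frac Y{a+X}\ge c\,\mathbb E'\frac X{a+X}.$$
So there is $c_1>0$ with $\mathbb P'(Y\ge c_1a)\ge c_1$.

*Raising weights.* Put $A=8/(c_1(u_1-u_0))$. Given $\omega'$, let $\xi_i$ be independent Bernoulli variables with means $\min(1,Av_i)1_{\{\omega_i'\le u_0\}}$. When $\xi_i=1$, redraw coordinate $i$ from $\nu$ conditioned on $[u_1,\infty)$. Call the result $\omega''$. By convexity,
$$F(\omega'')\ge F(\omega')+(u_1-u_0)\sum_im_i\xi_i .$$
Given $\omega'$, the sum has mean at least $AY-A^2\sum_iv_i^2$, and its variance is at most its mean. By (11), (13) and Chebyshev's inequality, $F(\omega'')\ge2a$ with probability at least $c_1/2$ when $a$ is large.

Given the earlier coordinates of both $\omega'$ and $\omega''$, the density of $\omega_i''$ differs from $1$ by at most $Cv_ie^{4|u|}$. Its relative entropy with respect to $\nu$ is therefore at most $Cv_i^2$. By the chain rule, convexity of entropy and (13), the law of $\omega''$ has relative entropy at most $C$ with respect to $\mathbb P$. Hence $\mathbb P(F\ge2a)\ge\delta'$. ∎

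## 6. The free energy exceeds its linear approximation

**Proposition 11.** *If $0<\chi_1<\chi_0$, then $\limsup_n\mathbb P(\log h_n\ge n^{\chi_1})>0$.*

Suppose that the proposition fails. We study the largest convex set of endpoints that can be reached at cost $B$, and derive two incompatible growth rates for its volume. The argument is in the spirit of Alexander's convex hull approximation [A].

Put $F(x,y)=\log Z(x,y)-\mathsf t(y-x)\Lambda_q$ and $F(y)=F(0,y)$. Then $F(x,z)\ge F(x,y)+F(y,z)$. Our assumption implies
$$\sup_{\mathsf t(y)\le B^{1/\chi_1}}\mathbb P(F(y)\ge B)\to0\qquad(B\to\infty).\tag{14}$$

### 6.1. Cheap vectors

Call $y$ *$B$-cheap* if $\mathbb P(F(y)\ge-B)\ge1-\varepsilon_0/2$. We call $B$ its cost. For fixed $C'$, $\delta$ and $m$, the following statements hold when the costs are large.

**(C1)** *A $B$-cheap vector satisfies $\|y\|_\infty\le CB^{1/\chi_0}$.*

Otherwise $n=\mathsf t(y)>B^{1/\chi_0}$. Cheapness and our assumption then give $\mathbb P(|\log h_n|\le n^{\chi_0})>1-\varepsilon_0$, contrary to Theorem 2.

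**(C2)** *If $\|y\|_\infty\le C'B^{1/\chi_0}$ and $\mathbb P(F(y)\ge-B)\ge\delta$, then $y$ is $2B$-cheap.*

Otherwise Lemma 10, applied to $F(y)+B$ with $a=B$, contradicts (14).

**(C3)** *If $y_i$ is $B_i$-cheap for $1\le i\le m$, then $\sum y_i$ is $2\sum B_i$-cheap.*

Disjoint time intervals are independent, so $\mathbb P(F(\sum y_i)\ge-\sum B_i)\ge2^{-m}$. Now use (C1) and (C2).

### 6.2. Controlled bodies

A *body* is an origin-symmetric compact convex set $S\subset\mathbb R^d$ containing $10\mathcal R$ and $[-10,10]^d$. Write $\|\cdot\|_S$ for its norm, $|S|$ for its volume, and $S_{\mathbb Z}=S\cap\mathbb Z^d$. Rounding to the lattice moves a point by at most $1/10$ in this norm. For bodies $S,S'$, rounding gives (R1) and (R2) below.

* **(R1)** Every lattice point of $\frac34(S+S')$ lies in $S_{\mathbb Z}+S'_{\mathbb Z}$.
* **(R2)** If $S'_{\mathbb Z}\subset RS$ with $R\ge1$, then $S'\subset3RS$.
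* **(R3)** Let $y\in\mathbb Z^d$ satisfy $\frac14\le\|y\|_S\le\frac12$, let $j\in\mathbb N$, and put $S^+=S+[-jy,jy]$. Then $|S^+|\ge2j8^{-d}|S|$. Every lattice point of $S^+$ has the form $iy+x_1+x_2$, with $i$ an integer, $|i|\le j$ and $x_1,x_2\in S_{\mathbb Z}$.

For the volume bound in (R3), note that the sets $iy+S/8$ have disjoint interiors. For the decomposition, round the coefficient of $y$ to the nearest integer and apply (R1) with $S'=S$.

Call a body $S$ *$B$-controlled with centre $o\in\mathbb Z^d$* if every vector in $o+S_{\mathbb Z}$ is $B$-cheap. Let $\mathcal V(B)$ be the supremum of the volumes of $B$-controlled bodies. This function is nondecreasing.

**Lemma 12.** *For large $B$, $\ cB^{d+1/3}\le\mathcal V(B)\le CB^{d/\chi_0}$.*

*Proof.* By (C1) and (R2), a $B$-controlled body and its centre lie within distance $CB^{1/\chi_0}$ of the origin. This gives the upper bound.

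For the lower bound, take $\theta=n^{-1/2}$. As in [CV],
$$e^{\theta\mathbb E\log h_{mn}}\le\mathbb Eh_{mn}^\theta\le\Big(\sum_{\mathsf t(y)=n}\mathbb Ee^{\theta F(y)}\Big)^m .$$
Letting $m\to\infty$ shows that the sum is at least one. By Lemma 5, some $y$ with $\mathsf t(y)=n$ has $\mathbb EF(y)\ge-C\sqrt n\log n$. Lemma 5 then gives $\mathbb EF(y)_-\le n^{2/3}$ for large $n$.

Let $S$ be the cube of radius $4\|y\|_\infty$, which is of order $n$. Each $x\in S_{\mathbb Z}$ is an integer combination of steps with coefficients of modulus at most $C_1n$, for a fixed integer $C_1$. Put $o=C_1n\sum_{z\in\mathcal R}z$. A single path shows that $\mathbb EF(o+x)_-\le Cn$.

The function $x\mapsto\mathbb EF(x)_-$ is subadditive. Apply (R3) with $j=\lfloor n^{1/3}\rfloor$. Every lattice point of $2o+jy+S^+$ then has $\mathbb EF_-\le Cn$, and so is $C'n$-cheap by Markov's inequality. Thus $\mathcal V(C'n)\ge cn^{d+1/3}$. ∎

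### 6.3. The volume cannot grow that fast

Put $\gamma=d/\chi_0+1$, and let $B$ range over the powers of $8$ above a fixed large threshold. Call $B$ *regular* if $\mathcal V(8B)(8B)^{-\gamma}\le\mathcal V(B')B'^{-\gamma}$ for all $B'\le8B$ in this range. By Lemma 12, $\mathcal V(B)B^{-\gamma}\to0$. So there are infinitely many regular $B$.

**Lemma 13.** *There is $C_*$ such that, for each fixed $k\ge1$, all sufficiently large regular $B$ satisfy $\mathcal V(8^kB)\le C_*8^{dk}\mathcal V(B)$.*

*Proof.* Fix an integer $j>8^{d+\gamma}$ and a negative power $\eta$ of $8$ with $\eta\le1/(8j)$. Put $R=\lceil(8^k+3)/\eta\rceil$. All limits below are along regular $B\to\infty$.

Choose a $B$-controlled body $S$ with centre $o$ and $|S|\ge\mathcal V(B)/2$. Choose an $\eta B$-controlled body $S'$ with centre $o'$ and $|S'|\ge\mathcal V(\eta B)/2$. Let $D=RS\cap\mathbb Z^d$.

*A bounded net.* By (R1) and (C3), the body $\frac12(S+S')$ is $8B$-controlled. By regularity, its volume is at most $2(8/\eta)^\gamma|S'|$. Take a maximal set $\mathcal N\subset D$ whose nonzero differences lie outside $S'$. The sets $w+S'/2$, $w\in\mathcal N$, are disjoint and lie in $R(S+S')$. So $\#\mathcal N$ is bounded independently of $B$, and $D\subset\mathcal N+S'_{\mathbb Z}$.

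*An independence observation.* Consider finitely many events $A_\alpha$, where $A_\alpha$ depends on the times in $[s_\alpha,t_\alpha)$. Let $A_\alpha^-$ depend on the times before $s_\alpha$, and $A_\alpha^+$ on the times from $t_\alpha$ on. If $\mathbb P(A^\pm_\alpha)\ge1/2$, then
$$\mathbb P\Big(\bigcup_\alpha A_\alpha^-\cap A_\alpha\cap A_\alpha^+\Big)\ge\frac14\,\mathbb P\Big(\bigcup_\alpha A_\alpha\Big).\tag{15}$$
To see this, order the indices by decreasing $s_\alpha$. The event that $A_\alpha$ is the first to occur is independent of $A^-_\alpha$. Then repeat the argument for the events $A^-_\alpha\cap A_\alpha$, ordered by increasing $t_\alpha$.

*Claim 1. With probability tending to one, $F(x,x')\le-\eta B$ for all $x,x'\in D$ with $\frac14\le\|x'-x\|_S\le\frac12$.*

Suppose not. Along a subsequence there are $w,w'\in\mathcal N$ such that, with probability bounded below, some violating pair has $x\in w+S'$ and $x'\in w'+S'$. The displacements from $w-o'$ to $x$ and from $x'$ to $w'+o'$ are $\eta B$-cheap. By (15), $F(w-o',w'+o')\ge-3\eta B$ with probability bounded below. By (C2), the vector $z=w'-w+2o'$ is $6\eta B$-cheap.

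Fix one deterministic pair $x,x'$ of this kind, and put $y=x'-x$. Then
$$y+4o'=z+(o'+x'-w')+(o'+w-x)$$
is a sum of cheap vectors of total cost $8\eta B$. For $|i|\le j$ and $x_1,x_2\in S_{\mathbb Z}$, we have
$$(jy+8jo'+2o)+iy+x_1+x_2=(j+i)(y+4o')+4(j-i)o'+(o+x_1)+(o+x_2).$$
The right side is a sum of boundedly many cheap vectors, of total cost at most $16j\eta B+2B\le4B$. By (C3) and (R3), the body $S+[-jy,jy]$ is $8B$-controlled. Hence
$$\mathcal V(8B)\ge j8^{-d}\mathcal V(B)>8^\gamma\mathcal V(B),$$
contrary to regularity.

*Claim 2. Uniformly over $8^kB$-cheap vectors $y$, the probability that $F(x,y)\le2B$ for all $x\in D$ tends to one.*

Otherwise (15) gives, along a subsequence, points $w\in\mathcal N$ for which $\mathbb P(F(w-o',y)\ge B)$ is bounded below. This contradicts (14), because $\|y-w+o'\|_\infty=O(B^{1/\chi_0})$.

*Conclusion.* Suppose that an $8^kB$-cheap vector $y$ lies outside $RS$. On any path from $0$ to $y$, set $x_0=0$, and let $x_{i+1}$ be the first later point with $\|x_{i+1}-x_i\|_S\ge1/4$. Steps have norm at most $1/10$, so these increments have norm at most $1/2$. The points $x_1,\dots,x_R$ therefore exist and lie in $D$.

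Sum over these points and use both claims. With probability tending to one,
$$F(y)\le R\log\#D-R\eta B+2B<-8^kB,$$
since $\log\#D=O(\log B)$. This contradicts cheapness.

So all $8^kB$-cheap vectors lie in $RS$. The lattice points of an $8^kB$-controlled body are differences of such vectors. By (R2), the body lies in $6RS$. Hence $\mathcal V(8^kB)\le(6R)^d\mathcal V(B)$, and $R\le C8^k$ with $C$ independent of $k$. ∎

**Proof of Proposition 11.** Choose $k_1\ge2$ with $C_*8^{dk_1}<8^{\gamma(k_1-1)}$. For large regular $B$, Lemma 13 shows that $\mathcal V(b)b^{-\gamma}$ is smaller at $b=8^{k_1}B$ than at $b=8B$. There is therefore another regular value in $(B,8^{k_1}B)$.

So every large $B$ has a regular value in $[8^{-k_1}B,B]$. Lemma 13 and monotonicity give, for each fixed $k$ and all large $B$,
$$\mathcal V(8^kB)\le C_*8^{d(k+k_1)}\mathcal V(B).$$
Iterating this and then letting $k\to\infty$ gives $\limsup_B\log\mathcal V(B)/\log B\le d$. This contradicts Lemma 12. ∎

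## 7. Proofs of Theorem 1 and Corollary 4

**Proof of Theorem 1.** Take $\chi=\chi_0/2$, and fix $\chi<\chi'<\chi_1<\chi_0$. Changing finitely many weights changes $\log h_n$ by an amount bounded in $n$. So each of the two events in the theorem has probability zero or one.

By Proposition 11, $\log h_n\ge n^{\chi_1}$ infinitely often with positive probability. This proves the statement about the limsup.

Suppose that $\liminf n^{-\chi}\log h_n>-\infty$ almost surely. Define the stopping time
$$\tau=n\wedge\min\{k\ge1:\log h_k<-n^{\chi'}\}.$$
Then $\mathbb P(\tau=n)\to1$. We always have $\log h_\tau\ge-n^{\chi'}-|\Lambda_q|-\max_x|\omega_x|$, where the maximum is over the sites reachable in at most $n$ steps. Proposition 11 therefore gives
$$\mathbb E\log h_\tau\ge cn^{\chi_1}-2n^{\chi'}$$
for infinitely many $n$.

Fix such an $n$, sufficiently large. Let $Y$ maximize $F(0,y)$ over $\mathsf t(y)=\tau$, with a deterministic rule for ties. Then
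$$\mathbb EF(0,Y)\ge\mathbb E\log h_\tau-d\log n>0 .$$
The environment from time $\tau$ on, seen from $Y$, is independent of the earlier weights and has the original law. Repeating the construction gives i.i.d. pieces of duration at most $n$ and positive mean gain. The law of large numbers yields $\limsup_mm^{-1}\log h_m>0$. This contradicts the definition of $\Lambda_q$. ∎

**Proof of Corollary 4.** Absorb $\lambda\cdot z$ into $p$ and an additive constant. This leaves $h_n$ and the disorder regime unchanged. Part 1 follows from Theorem 1 and (F2). Outside the stated exception, (F3) shows that disorder is either weak or very strong. Since $Z_1$ is not deterministic, part 2 follows from part 1 and (F1). ∎
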